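\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,a4}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[A local Borg--Marchenko theorem]{A local Borg--Marchenko theorem for differential forms on smooth Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M_1$, $M_2$ be smooth Riemannian manifolds of dimension $n\ge3$ with a common piece of boundary, and let $\Lambda_1$, $\Lambda_2$ be the Dirichlet-to-Neumann maps of their Hodge Laplacians on $k$-forms. When $M_2$ is complete, we show that a domain of $M_1$ adjacent to the boundary has an isometric copy in $M_2$ if and only if $\Lambda_1-\Lambda_2$ is controlled by the size of harmonic forms at the far edge of that domain. This is a version of Simon's local Borg--Marchenko theorem in several dimensions, with no analyticity, symmetry or sign condition. Without completeness, we show that $\Lambda_1=\Lambda_2$ if and only if the manifolds are isometric outside closed sets of capacity zero. Thus every smooth perfect cloak is obtained by blowing up such a set. For $0<k<n$ we assume that zero is not in the Dirichlet spectrum.
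\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper determines how much of a smooth Riemannian manifold is fixed by the boundary data of harmonic forms in two situations: when the data are known only up to an error, and when the manifold is not complete.

A real-analytic manifold of dimension $n\ge3$ is determined by the Dirichlet-to-Neumann map on functions, by \cite{LU} in the compact case and by \cite{LTU} in the complete case. Krupchyk, Lassas and Uhlmann \cite{KLU} proved the corresponding results for $k$-forms, using the boundary determination of \cite{JL}. In the non-compact case they imposed curvature bounds and a spectral assumption. Another boundary operator on forms is treated in \cite{JW}, again for analytic metrics. Analyticity has recently been removed in the preprint \cite{OA1}, for functions on compact manifolds. See \cite{OA2} for connections on a trivial bundle of rank two. All these results assume that the data agree exactly and that the manifolds are complete.

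In one dimension there is a finer result. Simon's local Borg--Marchenko theorem \cite{Si} says that two potentials agree on $[0,a]$ if and only if their Weyl functions at $-\tau^2$ differ by $O(e^{-2a'\tau})$ for every $a'<a$. This carries over to warped products by separation of variables. For general metrics, agreement in a collar and exponential smallness of $\Lambda_1-\Lambda_2$ appear in \cite{DEHKN} as two separate hypotheses. A related question in impedance tomography is whether the monotonicity inequalities characterize the support of a perturbation. Harrach and Ullrich \cite{HU} proved that they do for piecewise analytic conductivities, and under local sign conditions. Our first theorem gives a necessary and sufficient condition of this kind for arbitrary smooth metrics, on manifolds of unknown topology.

Once completeness is dropped, uniqueness fails. A point can be removed without changing the measurements, and blowing it up produces the cloak of \cite{GLU}. This construction grew out of an example in \cite{LTU}, which also motivated \cite{KLU}. Our second theorem shows that this is the only way in which uniqueness can fail. It also removes analyticity and the curvature bounds from the results of \cite{KLU} in dimensions $n\ge3$. We do not treat $n=2$.

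Both theorems come from a continuation theorem for a metric together with an \emph{arbitrary} fundamental solution of its Hodge Laplacian. For the Dirichlet Green's functions of compact manifolds and $k=0$, such a theorem is the main step of \cite{OA1}, and our proof shares its general scheme. One continues a mixed Green kernel towards the diagonal, uses its flux to transfer solutions, and improves a provisional bound on the difference of the metrics by interpolation. The central estimate of \cite{OA1} is obtained by spherical harmonic analysis on moving spheres. We replace it by an elementary virial identity for an ultrahyperbolic equation, in a conformal metric of negative curvature. This identity tolerates matrix-valued lower order terms, which lets us treat forms. No result of \cite{OA1} is used.

The paper is organized as follows. The rest of this section contains the assumptions and the main results, and Section \ref{sec_ex} illustrates them in Euclidean domains. Section \ref{sec_prod} concerns the continuation of kernels solving an elliptic system in each variable. Section \ref{sec_loc} proves the continuation theorem, and Section \ref{sec_glob} deduces the global results.

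\subsection{Notation}
Manifolds and metrics are smooth. Manifolds are connected, oriented and of dimension $n\ge3$, and they may have a boundary. We fix $0\le k\le n$ and consider real $k$-forms. We write $C_0^\infty(M)$ for the smooth compactly supported $k$-forms, $\Delta=d\delta+\delta d$ for the Hodge Laplacian, and
\[
\cE(\omega,\eta)=(d\omega,d\eta)_{L^2}+(\delta\omega,\delta\eta)_{L^2},\qquad \cE(\omega)=\cE(\omega,\omega).
\]
Manifolds on which measurements are made have non-empty boundary and satisfy the following hypothesis.

\medskip
\noindent\textbf{Assumption (A).} Either $k\in\{0,n\}$, or $\|\omega\|^2_{L^2}\le C\cE(\omega)$ for all $\omega\in C_0^\infty(M^{int})$.
\medskip

The second alternative is the spectral assumption of \cite{KLU}. It holds on compact manifolds with boundary, and hence on their open subsets. Under (A), ellipticity and, for $k=0,n$, the Poincar\'e inequality give
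\begin{equation}\label{coer}
\|\omega\|_{H^1(K)}^2\le C_K\,\cE(\omega),\qquad \omega\in C_0^\infty(M^{int}),\quad K\subset M\text{ compact}.
\end{equation}
Let $\cH_0(M)$ be the completion of $C_0^\infty(M^{int})$ with respect to $\cE$.

Let $\Gamma\subset\p M$ be open and non-empty. The Dirichlet data of $\omega$ are $(i^*\omega,i^*{*\omega})$, where $i:\p M\to M$ is the inclusion. Given smooth data $f$ with compact support in $\Gamma$, choose $\omega\in C_0^\infty(M)$ with these data, and let $u_f$ minimize $\cE$ on $\omega+\cH_0(M)$. Then $\Delta u_f=0$, and we set
\[
\langle\Lambda f,f'\rangle=\cE(u_f,u_{f'}).
\]
By Stokes' formula, $\Lambda$ carries the same information as the map $f\mapsto(i^*{*du_f},i^*\delta u_f)|_\Gamma$ used in \cite{JL,KLU}. We put $M^\Gamma=M^{int}\cup\Gamma$.

A relatively closed subset of $M^\Gamma$ is \emph{polar} if it misses $\Gamma$ and has Newtonian capacity zero in every chart. Such a set has measure zero and does not disconnect any open connected set. A form in $C_0^\infty(M^\Gamma)$ can be approximated in $H^1$ by forms that vanish near the set and have the same Dirichlet data.

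Below, $M_1$ and $M_2$ satisfy (A), and open subsets of their boundaries are identified with $\Gamma$ by an orientation preserving diffeomorphism. \emph{The form $u_f$ always refers to $M_1$.}

\subsection{The case of a complete manifold}

\begin{thm}\label{thm_BM}
Let $M_2$ be complete, and let $\Omega\subset M_1^\Gamma$ be a connected relatively open set containing $\Gamma$. The following are equivalent.
\begin{itemize}
\item[(i)] There is an isometric embedding $J:\Omega\to M_2$ with $J|_\Gamma=\mathrm{id}$.
\item[(ii)] For every compact $K\subset\Omega$ there are a compact $K'\subset\Omega$ and a constant $C$ such that
\begin{equation}\label{BM}
|\langle(\Lambda_1-\Lambda_2)f,f\rangle|\le C\|u_f\|^2_{H^1(K'\setminus K)}
\end{equation}
for all $f$ supported in $K\cap\Gamma$.
\end{itemize}
\end{thm}

Nothing is assumed about the size of $C$, or about the relation between the manifolds outside $\Omega$. Since $\Lambda_1-\Lambda_2$ is symmetric, \eqref{BM} implies the corresponding bilinear estimate.

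\subsection{The case of an arbitrary manifold}

\begin{thm}\label{thm_inv}
We have $\Lambda_1=\Lambda_2$ on $\Gamma$ if and only if there are polar sets $Z_j\subset M_j^\Gamma$ and an isometry $M_1^\Gamma\setminus Z_1\to M_2^\Gamma\setminus Z_2$ which is the identity on $\Gamma$. If $M_2$ is complete, one can take $Z_1=\emptyset$. If both manifolds are complete, they are isometric.
\end{thm}

For $k=0$ and compact manifolds, the last assertion is the uniqueness theorem of \cite{OA1}.

By a \emph{Green's operator} on a manifold $X$ without boundary we mean any continuous operator $\cG:C_0^\infty(X)\to C^\infty(X)$ with $\Delta\cG=\cG\Delta=I$ on $C_0^\infty(X)$. No boundary condition is imposed. The kernel of $\cG$ differs from that of a parametrix by a smooth kernel. We write $\R^n_-=\{x_n<0\}$.

\begin{thm}\label{thm_loc}
Let $g_1,g_2$ be metrics on a neighborhood of $0\in\R^n$, with Green's operators $\cG_1,\cG_2$. Suppose that $g_1=g_2$ on $\R^n_-$, and that the kernels of $\cG_1$ and $\cG_2$ agree on $\R^n_-\times\R^n_-$. Then there is an isometry from $g_1$ to $g_2$, defined near $0$, which is the identity on $\R^n_-$.
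\end{thm}

\section{Examples in Euclidean domains}\label{sec_ex}

In this section $k=0$. The first example is the direct analogue of Simon's theorem.

\begin{cor}
Let $(M,g)$ be compact with $\p M=S^{n-1}$, let $\Lambda_0$ be the map of the Euclidean unit ball, and let $0\le\rho<1$. The Euclidean shell $\{\rho<|x|\le1\}$ embeds isometrically in $M$, fixing the boundary, if and only if for every $\rho'>\rho$ there is $C$ such that
\[
|\langle(\Lambda_g-\Lambda_0)Y,Y'\rangle|\le C(\rho')^{l+l'}\|Y\|_{L^2}\|Y'\|_{L^2}
\]
for all spherical harmonics $Y,Y'$ of degrees $l,l'$.
\end{cor}

\begin{proof}
We have $\|u_Y\|_{H^1(|x|<s)}\le C(l+1)s^l\|Y\|$, so Theorem \ref{thm_BM} gives necessity. For sufficiency, take $\rho<\rho'<s<s'<1$, and let $K=\{|x|\ge s'\}$ and $K'=\{|x|\ge s\}$. If $f=\sum Y_l$, then $s^l\|Y_l\|\le C\|u_f\|_{L^2(K'\setminus K)}$ by orthogonality. Summing over $l,l'$ gives \eqref{BM}.
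\end{proof}

The second example removes the sign and analyticity conditions from the monotonicity test.

\begin{cor}
Let $\gamma_1,\gamma_2$ be smooth positive conductivities on the closure of a bounded smooth domain $O\subset\R^n$. Let $D\subset O$ be compact, with $\overline O\setminus D$ connected. Then $\gamma_1=\gamma_2$ outside $D$ if and only if for every open $V$ with $D\subset V\subset O$ there is $C$ such that
\[
|\langle(\Lambda_{\gamma_1}-\Lambda_{\gamma_2})f,f\rangle|\le C\int_V|\nabla u_f|^2dx,\qquad f\in C^\infty(\p O).
\]
\end{cor}

\begin{proof}
Necessity is the usual monotonicity inequality, see \cite{HU}. For sufficiency, let $g_j=\gamma_j^{2/(n-2)}dx^2$ and $\Omega=\overline O\setminus D$. Take $\chi\in C_0^\infty(\Omega)$ equal to $1$ near $K\cup\p O$, and put $V=O\setminus\supp\chi$. Caccioppoli's inequality gives \eqref{BM} with $K'=\supp\chi$. The resulting embedding $J$ is a M\"obius map by Liouville's theorem. Along $\p O$ we have $J=\mathrm{id}$ and $dJ=I$, so $J$ is the identity.
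\end{proof}

Finally, let $B$ be the closed unit ball, and let $D\subset B^{int}$ be compact with connected complement. Let $\sigma$ be a smooth anisotropic conductivity on $B\setminus D$, degenerating in any way at $D$. Suppose that it cloaks a grounded conductor occupying $D$. That is, the infimum of the energy over potentials with given boundary values and vanishing near $D$ is always the same as the energy in the homogeneous ball. By Theorem \ref{thm_inv}, $\sigma$ is then the push-forward of the unit conductivity by a diffeomorphism $B\setminus Z\to B\setminus D$ fixing $\p B$, where $Z$ is polar. The cloak of \cite{GLU} is the case $Z=\{0\}$.

\section{Continuation of product solutions}\label{sec_prod}

Here $L$ and $P$ are second order elliptic $m\times m$ systems with smooth real coefficients and scalar principal parts. A matrix function $\cK(x,y)$ is a \emph{product solution} if its rows solve $L_x\cK=0$ and its columns solve $P_y\cK=0$. Since $L_x+P_y$ is elliptic with scalar principal part, product solutions are smooth and have the unique continuation property.

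A function $\phi$ with $d\phi\neq0$ is a \emph{Carleman weight} for $P$ at a point if
\[
\nabla^2\phi(\xi,\xi)+\nabla^2\phi(\nabla\phi,\nabla\phi)>0\quad\text{whenever }\xi\perp\nabla\phi,\ |\xi|=|\nabla\phi|,
\]
in a metric conformal to the one given by the principal symbol. If this holds on the closure of a bounded open set $V$, then $\|e^{\tau\phi}u\|\le C\|e^{\tau\phi}Pu\|$ for $u\in C_0^\infty(V)$ and large $\tau$, by \cite[Theorem 8.3.1]{Ho}.

We recall the usual consequence. Let $S,U\subset V$ be open, let $\chi\in C_0^\infty(V)$, and let $a<c<b$. Suppose that $\supp d\chi$ is the union of a compact subset of $S$ on which $\phi\le b$ and a compact set on which $\phi\le a$. Suppose also that $\chi=1$ and $\phi\ge c$ on $U$. Then solutions of $Pu=0$ satisfy
\begin{equation}\label{two}
\|u\|_{L^2(U)}\le C\|u\|_{L^2(S)}^{1-\omega}\|u\|_{L^2(V)}^{\omega}
\end{equation}
with $\omega=(b-c)/(b-a)$. By iteration, \eqref{two} holds with some $\omega<1$ whenever $V$ is connected, $S\ne\emptyset$ and $U\Subset V$. The same exponent works for all operators whose principal parts are $C^1$-close to that of $P$.

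The next lemma is a version of the classical cross theorem, proved by the common basis method of \cite{Za,Ze}. See also \cite{OA1}.

\begin{lem}\label{lem_cross}
Let $V_1$ be connected. Suppose that \eqref{two} holds for $L$ on $(S_1,U_1,V_1)$ and for $P$ on $(S_2,U_2,V_2)$, with $\omega_1+\omega_2<1$. Let $\cK$ be a square integrable product solution on $(V_1\times S_2)\cup(S_1\times V_2)$. Then there is a product solution on $U_1\times U_2$ which equals $\cK$ for $y\in U_2\cap S_2$.
\end{lem}

\begin{proof}
Let $H$ be the Hilbert space of solutions of $L$ in $L^2(V_1)$, and let $\iota:H\to L^2(S_1)$ be the restriction map, which is injective. Let $\Pi_j$, $j\ge0$, be the spectral projection of $\iota^*\iota$ for $(4^{-j-1},4^{-j}]$. For $y\in V_2$ set, row by row,
\[
\cK_j(\cdot,y)=(\iota^*\iota)^{-1}\Pi_j\iota^*\big(\cK(\cdot,y)|_{S_1}\big).
\]
This is a product solution on $V_1\times V_2$ of norm $O(2^j)$. For $y\in S_2$ it equals $\Pi_j\cK(\cdot,y)$, so its norm on $V_1\times S_2$ is $O(1)$. Expanding in a basis of $H$ and using \eqref{two} with H\"older's inequality, we get $\|\cK_j\|_{L^2(V_1\times U_2)}\le C2^{j\omega_2}$. On the range of $\Pi_j$ we have $\|u\|_{L^2(U_1)}\le C2^{-j(1-\omega_1)}\|u\|_H$. Hence $\sum\cK_j$ converges in $L^2(U_1\times U_2)$, and the sum has the required properties.
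\end{proof}

\begin{lem}\label{lem_ext}
Let $\rho$ be smooth near $(0,0)$, with $\rho(0,0)=0$ and
\[
\rho(x,y)\ge\phi_1(x)+\phi_2(y)+c(|x|^2+|y|^2),\qquad c>0,
\]
where $\phi_1,\phi_2$ vanish at $0$ and are Carleman weights there for $L$ and $P$. Then every product solution on $\{\rho>0\}$ extends to a neighborhood of $(0,0)$.
\end{lem}

\begin{proof}
Changing coordinates in each factor, we may assume that $\phi_1=x_n$ and $\phi_2=y_n$. For small $\mu>0$, let $f(t)=t-\mu t^2$. Then $f(x_n)$ is still a Carleman weight on a small ball $\{|x|\le\ell\}$. Take $0<\sigma\ll s\ll c\ell^2$, and in each factor put
\begin{gather*}
V=\{|x|<\ell,\ x_n>-s\},\qquad S=\{x\in V:x_n+c|x|^2>s+\sigma\},\\
U=\{x_n>-\sigma,\ x_n+c|x|^2<s+2\sigma\}.
\end{gather*}
Then $\rho\ge\sigma$ on $V\times S$ and on $S\times V$. Cutting off where $-s<x_n\le-s+\sigma$ and where $s+2\sigma\le x_n+c|x|^2\le s+3\sigma$, we obtain \eqref{two} with
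\[
\omega=\frac{f(s+3\sigma)-f(-\sigma)}{f(s+3\sigma)-f(-s+\sigma)}.
\]
As $\sigma\to0$ this tends to $(1-\mu s)/2<1/2$, so Lemma \ref{lem_cross} gives a product solution on $U\times U$. The segment $\{(0,te_n):0<t<s+3\sigma/2\}$ lies in $\{\rho>0\}\cap(U\times U)$ and reaches $U\times S$. By unique continuation along it, the new solution agrees with the old one on $\{\rho>0\}$ near $(0,0)$.
\end{proof}

Let $h$ be a metric, and let $\mathcal O$ be an open set of pairs $(x,y)$ whose slices $\mathcal O_y$ are Euclidean balls. Suppose that a product solution $\cK$ is given on an outer shell of each slice. We only consider closed $h$-balls which lie in the slices and are diffeomorphic images of balls under the exponential map. Define $R_h(y_0)$ as the infimum of those $R>0$ for which $\cK$ extends to $\mathcal O\cap\{d_h(x,y)>R\}$ for $y$ near $y_0$. The complement of a ball in a slice is connected, so the extension is unique. The function $R_h$ is upper semicontinuous.

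\begin{lem}\label{lem_max}
Let $R=R_h(y_0)>0$. Suppose that the sectional curvature of $h$ is at most $-\kappa$ on the closed ball of radius $R$ about $y_0$, where $0<\kappa\le1$. Let $h_1,h_2$ be metrics conformal to those of $L,P$, and suppose that
\[
|h_j-h|+|\nabla^hh_j|\le c_n\kappa\min(R,1),
\]
on that ball for $j=1$ and at $y_0$ for $j=2$. Here $c_n$ is a small dimensional constant. If $\phi$ is convex for $h$ and $|d\phi|\le1/2$, then $R_h+\phi$ has no local maximum at $y_0$.
\end{lem}

\begin{proof}
Suppose that it has. Then, for $y$ near $y_0$, $\cK$ is defined where
\[
\rho:=d_h(x,y)+\phi(y)-R-\phi(y_0)>0.
\]
Let $d_h(x_0,y_0)=R$. Given tangent vectors $v,w$ at $x_0,y_0$, let $\xi$ be the Jacobi field along the connecting geodesic whose end values are their normal parts $v_\perp,w_\perp$. The second variation formula gives
\[
\nabla^2\rho\big((v,w),(v,w)\big)\ge\int_0^R(|\xi'|^2+\kappa|\xi|^2)\,ds\ge\kappa'(|v_\perp|^2+|w_\perp|^2),
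\]
with $\kappa'=\kappa\min(R,1)/4$. In normal coordinates at $x_0$ put
\[
\phi_1(v)=d_x\rho\cdot v+\frac{\kappa'}2|v_\perp|^2-\frac{\kappa'}8|v|^2,
\]
and define $\phi_2$ at $y_0$ in the same way. The gradients of these functions have length between $1/2$ and $3/2$, and their Hessians have trace at least $\kappa'/2$ on every two-plane. So they are Carleman weights for $h_1,h_2$ if $c_n$ is small, and Lemma \ref{lem_ext} applies at $(x_0,y_0)$.

Cover the sphere $d_h(\cdot,y_0)=R$ by finitely many of the resulting neighborhoods. We take them to be products in the coordinates $(s,\vartheta,y)$, where $x=\exp_y(s\vartheta)$, with common ranges of $s$ and $y$. The extensions agree on overlaps by unique continuation along radial segments. Hence $R_h(y_0)<R$, a contradiction.
\end{proof}

\section{The local problem. Proof of Theorem \ref{thm_loc}}\label{sec_loc}

\subsection{The mixed kernel}
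We may assume that $g=g_1$ is Euclidean at $0$. In coordinates the Hodge Laplacians are $m\times m$ systems $P_1,P_2$, with $m=\binom nk$. Write $\cG_jF(y)=\int G_j(x,y)F(x)\,dx$, and let $L$ be the transpose of $P_1$. Off the diagonal, set
\[
\cK=G_1\quad\text{for }y_n<0,\qquad \cK=G_2\quad\text{for }x_n<0.
\]
By hypothesis this is a well defined product solution for $L$ and $P_2$.

\begin{lem}\label{lem_rough}
There is $c_0>0$ such that, near $(0,0)$, $\cK$ extends to a product solution on $\{x\ne y,\ \min(x_n,y_n)<c_0|x-y|\}$.
\end{lem}

\begin{proof}
For a point $p$ near $0$ with $p_n=0$, and for small $s>0$, put
\begin{gather*}
V_1=\{s/4<|x-p|<4s\},\qquad U_1=\{s/2<|x-p|<2s\},\\
V_2=B(p,s/8),\qquad U_2=B(p,cs),\qquad S_j=V_j\cap\R^n_-.
\end{gather*}
Rescale to $p=0$ and $s=1$. The principal parts are then close to the Euclidean one, so \eqref{two} holds on the first triple with a fixed $\omega_1<1$. On the second triple, use the weight $e^{-N(y_n+|y|^2)}$ with $N$ large and fixed. Cut off where $-3c\le y_n\le-2c$ and where $1/200\le y_n+|y|^2\le1/100$. This gives $\omega_2=O(c)$.

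For small $c$, Lemma \ref{lem_cross} gives an extension to $U_1\times U_2$. It equals $G_1$ for $y_n<0$ and, by unique continuation in $y$, equals $G_2$ for $x_n<0$. Exchanging $x$ and $y$ gives a second family of extensions.

The overlap of two of these product sets is again a product. Its factors are invariant under rotations about a line in $\{x_n=0\}$, so each of their components meets $\R^n_-$. Thus all the extensions agree. Finally, if $0\le y_n<c|x-y|/2$, then $(x,y)\in U_1\times U_2$ for $p=(y',0)$ and $s=|x-p|$. The case of small $x_n$ is symmetric.
\end{proof}

Let $u$ solve $P_1u=0$ on a small ball about $0$, and let $\chi$ be a cutoff in this ball which equals $1$ near $0$. For $y$ near $0$ define
\begin{equation}\label{T}
Tu(y)=\int\cK(x,y)P_1(\chi u)(x)\,dx.
\end{equation}
Then $P_2Tu=0$, and $Tu=u$ on $\R^n_-$.

\subsection{Normalization}
By perturbing harmonic polynomials on a small ball, we find a finite dimensional space $\mathcal S$ of solutions of $P_1$ with the following property. For each $y$ near $0$, taking the $2$-jet at $y$ maps $\mathcal S$ bijectively onto the $2$-jets that satisfy the equation at $y$. A \emph{matrix solution} is a matrix with columns in $\mathcal S$. We make three changes.

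First, choose a matrix solution $\mathcal U$ with $\mathcal U(0)=I$. Replace $P_1$ by $\mathcal U^{-1}P_1\mathcal U$, and $P_2$ by $(T\mathcal U)^{-1}P_2(T\mathcal U)$. The constants are now solutions of both systems, they belong to $\mathcal S$, and they are fixed by $T$.

Second, let $E_x^j$ be matrix solutions, depending smoothly on $x$, with $E^j_x(x)=0$ and $\p_iE_x^j(x)=\delta_i^jI$. Consider the equations
\[
\tr\,(TE_x^j)(y)=0,\qquad j=1,\dots,n.
\]
They hold for $x=y\in\overline{\R^n_-}$, and their Jacobians in $x$ and $y$ at the origin are $-mI$ and $mI$. So they define a local diffeomorphism $y\mapsto x$ which is the identity on $\R^n_-$. We use it as the new coordinate system for $P_2$. Then
\[
\mu^j(y):=(TE^j_y)(y)\quad\text{satisfies}\quad\tr\mu^j=0.
\]

Third, we multiply $P_2$ by a positive function, equal to $1$ on $\R^n_-$, so that the two systems take the form
\begin{gather*}
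P=-g^{ij}\p_i\p_j+A^j\p_j,\qquad \tilde P=P+Q,\\
Q=-a^{ij}\p_i\p_j+b^j\p_j,\qquad g_{ij}a^{ij}=0.
\end{gather*}
Here $Q=0$ on $\R^n_-$. We transform $\cK$, $G=G_1$ and $L$ accordingly. Lemma \ref{lem_rough} remains true with a smaller $c_0$, and $\cK=G$ for $y_n<0$. The main task is to show that $Q=0$ near $0$.

For $u\in\mathcal S$ put
\[
w_u=Tu-u,\qquad e_u=w_u-\mu^j\p_ju.
\]
Let $w$ and $e$ denote the collections of these functions, with $u$ running over a basis of $\mathcal S$. Let $|\cdot|_j$ be the sum of the moduli of the derivatives of order at most $j$ at a given point.

\begin{lem}\label{lem_coef}
Near $0$ we have
\[
|b|_1\le C(|a|_1+|w|_3),\qquad |a|_1\le C|e|_3+C|w|_3(|a|_1+|b|_1).
\]
\end{lem}

\begin{proof}
Since $\tilde PTu=0$, we have $Qu=-\tilde Pw_u$. Taking $u=E^j_y$ and evaluating at $y$, we express $b^j$ linearly in terms of $a$ and the derivatives of $w$ of order at most two. The coefficients are smooth, and the first estimate follows.

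Next let $H$ be a symmetric matrix with $g^{ij}(y)H_{ij}=0$. Let $u$ be the matrix solution with vanishing $1$-jet at $y$ and $\p_i\p_ju(y)=H_{ij}I$. At $y$,
\[
\tilde P(\mu^l\p_lu)=-2(g^{ij}+a^{ij})(\p_i\mu^l)H_{jl}+(A^i+b^i)\mu^lH_{il}-(g^{ij}+a^{ij})\mu^l\p_{ijl}u.
\]
Differentiating $Pu=0$ gives $-g^{ij}\p_{ijl}u=(\p_lg^{ij})H_{ij}I-A^iH_{il}$ at $y$. Now take the trace in $Qu=-\tilde Pe_u-\tilde P(\mu^l\p_lu)$. Since $\tr\mu^l=0$ and $\tr[A^i,\mu^l]=0$, we get
\[
m\,a^{ij}H_{ij}=\tr\tilde Pe_u+\tr(b^i\mu^l)H_{il}-a^{ij}\tr(\mu^l\p_{ijl}u).
\]
The left hand sides determine $a$, because $a$ is trace free. Also, $\mu$ is a linear combination of the $w_u$ with smooth coefficients. The second estimate follows.
\end{proof}

\subsection{A thin tube}
We now dilate the coordinates by $x\mapsto\ell x$, multiplying the operators by $\ell^2$ and the kernels by $\ell^{n-2}$. As $\ell\to0$, the operators $L,P,\tilde P$ converge to the Euclidean Laplacian in $C^\infty$ on bounded sets. On such sets we have, uniformly in $\ell$,
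\begin{gather}
|\p^\gamma G(x,y)|\le C|x-y|^{2-n-|\gamma|},\qquad|\gamma|\le2,\label{G}\\
|a|_1+|b|\le C_N\ell^N(y_n)_+^N\quad\text{for every }N.\label{flat}
\end{gather}
Let $\mathbb H$ be the hyperbolic metric $(1+x_n)^{-2}dx^2$ on $\{x_n>-1\}$, and put
\[
\Psi(x)=\frac{4-|x+e_n|^2}{1+x_n},\qquad\cC=\{x_n\ge0,\ \Psi\ge1\}.
\]
The set $\cC$ is compact. On it we have $0\le x_n\le3-\Psi$, while $\Psi(0)=3$. The superlevel sets of $\Psi$ are parts of Euclidean balls of radius at least $2$. The hyperbolic Hessian of $\Psi$ is $\Psi\,\mathbb H$.

We have
\[
\cosh d_{\mathbb H}(x,y)=1+\frac{|x-y|^2}{2(1+x_n)(1+y_n)}.
\]
So Lemma \ref{lem_rough} gives $R_0$, independent of $\ell$, such that $\cK$ is defined on the shell $R_0<d_{\mathbb H}<R_0+1$. This holds for $y$ in any given compact set, once $\ell$ is small. We define the radii $R_h$ using $\mathcal O=\{d_{\mathbb H}<R_0+1\}$. They vanish on $\R^n_-$.

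\begin{lem}\label{lem_thin}
For every $\varepsilon_0>0$ we have $R_{\mathbb H}\le\varepsilon_0$ on $\cC$ if $\ell$ is small enough.
\end{lem}

\begin{proof}
Inside the hemisphere $\Sigma=\{|y+e_n|=N\}$ let $\phi=\sigma\,d_{\mathbb H}(\cdot,\Sigma)$, which is convex. Choose $\sigma\le1/2$ with $\sigma\operatorname{diam}_{\mathbb H}\cC\le\varepsilon_0/2$. Then choose $N>3$ with $\phi(0)=\sigma\log N>R_0$. On the compact set $\{y_n\ge0,\ |y+e_n|\le N\}$ we have $\phi\le\phi(0)$.

If $R_{\mathbb H}>\varepsilon_0$ somewhere on $\cC$, then the maximum of $R_{\mathbb H}+\phi$ on this compact set exceeds $\phi(0)+\varepsilon_0/2$. It is therefore attained off $\Sigma$, at a point where $R_{\mathbb H}\ge\varepsilon_0/2$. Since $R_{\mathbb H}=0$ on $\R^n_-$, it is a local maximum. For small $\ell$ this contradicts Lemma \ref{lem_max}.
\end{proof}

\subsection{A family of negatively curved metrics}
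For $t\ge0$ and small $\theta,\eta\in(0,1/4)$, set
\begin{gather*}
\psi=\Psi-3+\eta,\qquad\lambda=1+\int_0^te^{s\psi}\,ds,\\
r=\theta(1+x_n)\lambda^{-5},\qquad\hat g=r^{-2}g,\qquad\epsilon=\theta\lambda^{-4},\qquad\kappa=\theta^2\lambda^{-10}.
\end{gather*}
We work in a fixed small neighborhood of $\cC$, on which $\Psi\ge1/2$ and $\psi\le1$. There
\begin{equation}\label{scales}
\kappa\asymp r^2,\qquad r\le C\epsilon,\qquad\epsilon^{5/2}=\theta^{1/2}\kappa.
\end{equation}

Constants will be chosen in the order $c_1,\theta,\ell,\eta$, where $c_1$ is introduced below. We always take $\ell\le\theta$. Constants $c,C$ are independent of $\theta,\ell,\eta,t$. Constants $C_*$ may depend on $c_1,\theta,\ell$, but not on $\eta$ or $t$.

For small $\ell$, the metric $(1+x_n)^{-2}g$ has curvature at most $-1/2$, and $\psi$ is convex for it. As a function of $\psi$, $\log\lambda$ is increasing and convex, because $\lambda$ is the Laplace transform of a positive measure. If $\varphi$ is convex, then passing from $h$ to $e^{2\varphi}h$ changes a sectional curvature $K_h$ to one that is at most $e^{-2\varphi}K_h$. Hence
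\begin{equation}\label{curv}
\text{the sectional curvature of $\hat g$ is at most }-\kappa/2.
\end{equation}
We also have
\begin{equation}\label{lam}
0\le\p_t\lambda\le\lambda,\qquad\lambda\le1+|\psi|^{-1}\ \text{ if }\psi<0,\qquad|\p_\psi^j\lambda|\le C_j\lambda^{j+1}.
\end{equation}
To see the last bound when $\psi\ge0$, use $\p^j_\psi\lambda\le t^j\lambda$ and $t\le\lambda$. When $\psi<0$, put $\tau=\min(t,|\psi|^{-1})$ and use $\p_\psi^j\lambda\le C_j\tau^{j+1}$ and $\tau\le e\lambda$.

Thus, in the coordinates $\lambda(y)(x-y)$ on a fixed small ball, the metrics $\epsilon(y)^2\hat g$ form a bounded and uniformly positive family in $C^\infty$. Let
\[
\rho=d_{\hat g}(x,y),\qquad\Phi=\rho^2/2,\qquad\rho_*=c_1/\epsilon(y),
\]
with $c_1$ small. For $\rho\le4\rho_*$, the function $\Phi$ is smooth, the values of $r,\epsilon,\kappa$ at $x$ and at $y$ are comparable, and $|x-y|\asymp r\rho$. From now on these quantities are evaluated at $y$, and norms, gradients and volume refer to $\hat g$ in each variable. Write $\hat\Delta=\Div\nabla$ for the scalar Laplacian of $\hat g$. Then
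\begin{equation}\label{sym}
|\nabla^2\Phi|\le C,\qquad|\hat\Delta_x\Phi-\hat\Delta_y\Phi|\le C\epsilon^3\rho^3.
\end{equation}
Indeed, in the metric $\epsilon(y)^2\hat g$ we have $\Delta_x\Phi=n-\frac13\mathrm{Ric}(z,z)+O(|z|^3)$, with $|z|=\epsilon\rho$. The expansion of $\Delta_y\Phi$ has the same first two terms, up to $O(|z|^3)$.

Let $R_t=R_{\hat g}$ and $\alpha=n/2+3/4$, so that $\alpha\ge9/4$. We shall prove that for every $t\ge0$,
\begin{equation}\tag{$H_t$}
R_t\le\tfrac34,\qquad|a|_1\le r^\alpha,\qquad|b|\le r^{\alpha-1}\qquad\text{on }\cC,
\end{equation}
where $|a|_1$ and $|b|$ are taken in the dilated coordinates.

On the \emph{edge} $\cC\cap\{\Psi\le2\}$ we have $\lambda\le3$. By Lemma \ref{lem_thin} we can choose $\ell$ so small that $R_t\le1/4$ on the edge for all $t$ and $\eta$. We can also arrange that $\cK$ and its derivatives are bounded by $C_*$ when $y$ is in the edge and $1/2\le\rho\le4\rho_*$. Lemma \ref{lem_thin} and \eqref{flat} also give $(H_0)$ for small $\ell$.

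\subsection{The virial estimate}
Assume $(H_t)$. Formula \eqref{T} now makes sense for any solution $u$ of $P$ on a $\hat g$-ball about $y$ of radius greater than $3/4$, with $\chi=1$ near the closed ball of radius $3/4$. The result does not depend on $\chi$, and for $u\in\mathcal S$ it agrees with the earlier $Tu$ by unique continuation. For $\rho>3/4$ set
\[
\nu_y(u)=Tu(y)-u(y),\qquad\cW(x,y)=\nu_y\big(G(x,\cdot)\big).
\]
Then $\cW=0$ for $y_n<0$, and
\begin{equation}\label{W}
L_x\cW=0,\qquad\tilde P_y\cW=-Q_yG,\qquad\nu_y(u)=\int\cW(x,y)P(\chi u)(x)\,dx.
\end{equation}
The last formula follows by applying $\nu_y$ to $u(z)=\int G(x,z)P(\chi u)(x)\,dx$. Define
\[
v=\big(r(x)r(y)\big)^{(n-2)/2}\cW,\qquad\fm(y)=\|v(\cdot,y)\|_{H^1(1<\rho<2)}.
\]
Let $\hat g_2^{-1}=r^2(g^{-1}+a)$. By \eqref{W}, \eqref{G}, $(H_t)$ and the conformal covariance of the conformal Laplacian,
\begin{equation}\label{eqs}
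\begin{aligned}
|\hat\Delta_xv|&\le C(\theta r|d_xv|+\epsilon^2|v|),\\
|\Div_y(\hat g_2^{-1}d_yv)|&\le C(\theta r|d_yv|+\epsilon^2|v|+q),\qquad q=r^\alpha\rho^{1-n}.
\end{aligned}
\end{equation}
Let $d_\perp v$ be the part of $d_xv$ tangent to the spheres $\rho=\mathrm{const}$.

\begin{lem}\label{lem_m}
For small $\theta$ the following hold.
\begin{itemize}
\item[(a)] $|\nu_y(u)|\le C\fm\sup_{\rho<7/4}|u|$ for every solution $u$ of $P$.
\item[(b)] $|v|+\rho|d_xv|\le C\fm\rho^{1-n}$ for $2\le\rho\le4\rho_*$.
\item[(c)] $\fm\le C\|d_\perp v\|_{L^2(1<\rho<2)}$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) follows from \eqref{W} and interior estimates. Since $\nu_y$ annihilates constants, (b) follows by applying (a) to $G(x,\cdot)-G(x,y)$ and to its $x$-derivatives, using \eqref{G}.

For (c), use polar coordinates on $(1,2)\times S^{n-1}$. Expansion in spherical harmonics gives
\[
\|\p_\rho v\|_{L^2}\le C\big(\|v\|_{L^2_\rho H^1}+\|\p^2_\rho v\|_{L^2_\rho H^{-1}}\big).
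\]
The equation in $x$ bounds the last term by $C(\|v\|_{L^2_\rho H^1}+\|\p_\rho v\|_{L^2_\rho H^{-1}})$. Interpolating in $\rho$ to absorb $\|\p_\rho v\|_{L^2_\rho H^{-1}}$, we get
\[
\fm\le C(\|d_\perp v\|_{L^2}+\|v\|_{L^2}).
\]
Suppose that (c) fails along a sequence with $\theta\to0$. Normalize so that $\fm=1$, and pass to a limit in normal coordinates, using (b). The limit is a non-zero Euclidean harmonic function on $\{\rho>1\}$, which is radial and is $O(\rho^{1-n})$. No such function exists.
\end{proof}

\begin{prop}\label{prop_vir}
If $c_1$, $\theta$ and $\ell$ are chosen small, in this order, then $(H_t)$ implies
\[
\int_{\cC\cap\{\Psi\ge2\}}r^{2-n}\,\fm^2\,dy\le C_*.
\]
\end{prop}

\begin{proof}
On the product, consider the indefinite quadratic forms on covectors
\[
p_0=\hat g^{-1}(x)\oplus\big(-\hat g^{-1}(y)\big),\qquad
p=\hat g^{-1}(x)\oplus\big(-\beta\hat g_2^{-1}(y)\big),\qquad\beta=|d_y\rho|_{\hat g_2}^{-2}.
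\]
The factor $\beta$ is chosen so that the level sets of $\rho$ are characteristic:
\begin{equation}\label{char}
p(d\rho,d\rho)=0.
\end{equation}
By $(H_t)$ we have $|p-p_0|+\rho|\nabla p|\le Cr^\alpha$. Let $\Box=\Div(p\,d\,\cdot)$. Since $v$ solves an equation in each variable separately, \eqref{eqs} gives
\begin{equation}\label{box}
|\Box v|\le C(\theta r|dv|+\epsilon^2|v|+q)\qquad\text{for }1\le\rho\le4\rho_*.
\end{equation}

We use the vector field $X=p\,d\Phi$ as a multiplier, in the manner of Morawetz \cite{Mo}. Let
\[
Y=(Xv)\,p\,dv-\tfrac12p(dv,dv)X,
\]
summed over the entries of $v$. Then
\begin{equation}\label{vir}
\Div Y=(\Box v)(Xv)-\tfrac12(\mathcal L_Xp)(dv,dv)-\tfrac12(\Div X)\,p(dv,dv).
\end{equation}
By \eqref{char}, $Y\rho=\rho\,p(d\rho,dv)^2\ge0$. So for every compactly supported cutoff $\zeta\ge0$,
\begin{equation}\label{flux}
\int_{\rho>1}\zeta\Div Y\le\int_{\rho>1}|d\zeta||Y|\le C\int_{\rho>1}\rho\,|d\zeta|\,|dv|^2.
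\end{equation}

\emph{The main term.} If $p$ is replaced by $p_0$, the second term in \eqref{vir} becomes the Hessian of $\Phi$ evaluated on $(\nabla_xv,-\nabla_yv)$. Let $\xi$ be the Jacobi field with these end values along the connecting geodesic, parametrized by $[0,1]$. Let $H=\nabla_xv+\nabla_yv$, where the second vector is parallel transported to $x$. By \eqref{curv}, the Hessian is at least
\[
\int_0^1\big(|\xi'|^2+c\kappa\rho^2|\xi_\perp|^2\big)\,ds\ge c\big(|H|^2+\kappa|d_\perp v|^2\big).
\]
Passing from $p_0$ to $p$ changes this term by $O(r^\alpha)|dv|^2$.

\emph{The other terms.} By \eqref{sym}, $|\Div X|\le C(\epsilon^3\rho^3+r^\alpha)$. The vector $\nabla_y\Phi$ is the parallel transport of $-\nabla_x\Phi$, so
\[
|Xv|\le\rho|H|+Cr^\alpha\rho|dv|.
\]
Combining these bounds with \eqref{box}, we obtain
\[
\Div Y\ge c\big(|H|^2+\kappa|d_\perp v|^2\big)-C\big(\varpi|dv|^2+\epsilon^4\rho^2|v|^2+\rho^2q^2\big),
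\]
where $\varpi=\theta^2\kappa\rho^2+r^\alpha+\epsilon^3\rho^3$. From \eqref{scales} and $\epsilon\rho\le4c_1$ we get
\[
\varpi\le C(\theta+c_1^3),\qquad\varpi\le C\theta^{1/4}\kappa\rho^{5/2}.
\]
Now $|dv|\le|H|+2|d_xv|$. For small $c_1$ and $\theta$, the first bound allows us to absorb $\varpi|H|^2$. We fix $c_1$ at this point. Since $n\ge3$, Lemma \ref{lem_m}(b) gives the following bounds for integrals in $x$ over $1<\rho<4\rho_*$:
\begin{gather*}
\int\varpi|d_xv|^2\le C\theta^{1/4}\kappa\fm^2,\qquad
\int\epsilon^4\rho^2|v|^2\le C\epsilon^3\fm^2\le C\theta^{1/2}\kappa\fm^2,\\
\int\rho^2q^2\le Cr^{2\alpha}\rho_*\le Cr^{n+1/2}.
\end{gather*}
The volume element in $y$ is comparable to $r^{-n}dy$, so the last bound has a bounded integral over $\cC$.

\emph{The cutoff.} Take $\zeta=\zeta_1(\Psi(y))^2\zeta_0(\rho/\rho_*)$. Here $\zeta_1=1$ on $[2,\infty)$ and $\zeta_1=0$ on $(-\infty,3/2]$, while $\zeta_0=1$ on $[0,1]$ and $\zeta_0=0$ on $[2,\infty)$. Since $v=0$ for $y_n<0$, all integrands have compact support, with $y\in\cC$. Terms containing $d\zeta_1$ are supported over the edge and contribute at most $C_*$.

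The remaining part of the right hand side of \eqref{flux} is at most
\[
C\int_{\rho_*<\rho<2\rho_*}\zeta_1^2|dv|^2.
\]
We estimate $d_xv$ by Lemma \ref{lem_m}(b). We estimate $d_yv$ by Caccioppoli's inequality for the second equation in \eqref{eqs}, with a cutoff $\zeta_1\tilde\zeta_0(\rho/\rho_*)$ supported in $\rho_*/2<\rho<4\rho_*$. This bounds the last integral by
\[
C\int\zeta_1^2\rho_*^{-n}\fm^2\,d\hat V_y+C_*\le C\theta^{1/2}\int\zeta_1^2\kappa\fm^2\,d\hat V_y+C_*.
\]

Finally, Lemma \ref{lem_m}(c) bounds the main term from below, and \eqref{flux} becomes
\[
(c-C\theta^{1/4})\int\zeta_1^2\kappa\fm^2\,d\hat V_y\le C_*.
\]
Choosing $\theta$ small completes the proof.
\end{proof}

\subsection{End of the proof}
We claim that, for suitable $\ell$ and $\eta$ independent of $t$, $(H_t)$ implies
\begin{equation}\label{better}
R_t\le\tfrac12,\qquad|a|_1\le\tfrac12r^\alpha,\qquad|b|\le\tfrac12r^{\alpha-1}\qquad\text{on }\cC.
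\end{equation}

If the maximum of $R_t$ on $\cC$ exceeded $1/2$, it would be attained off the edge, and so it would be a local maximum. Since $r^\alpha\le C\theta^{1/4}\kappa$, this contradicts Lemma \ref{lem_max} with $h=h_1=\hat g$, $h_2=\hat g_2$ and $\phi=0$.

Consider next the points of $\cC$ where $3-\Psi\ge2\eta$. By \eqref{lam}, $r\ge c\theta(3-\Psi)^5$ there. Since $y_n\le3-\Psi$, the bounds on $a$ and $b$ follow from \eqref{flat} with $N\ge5\alpha$, provided that $\ell$ is small in terms of $\theta$. We now fix $\ell$.

Let $y\in\cC$ satisfy $3-\Psi(y)<2\eta$. Choose a Euclidean ball $D$ of fixed small radius such that $y\in\p D$ and $\Psi\ge\Psi(y)$ on $D$. Then $r\le Cr(y)$ on $D$. For $u\in\mathcal S$ we have
\[
w_u(z)=\nu_z\big(u-u(z)\big),\qquad e_u(z)=\nu_z\big(u-u(z)-E^j_z\p_ju(z)\big).
\]
The arguments of $\nu_z$ are solutions vanishing at $z$ to first and second order respectively. So Lemma \ref{lem_m}(a) gives $|w|\le C_*r\fm$ and $|e|\le C_*r^2\fm$. Both $w$ and $e$ vanish on $\R^n_-$, and Proposition \ref{prop_vir} yields
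\[
\|w\|_{L^2(D)}\le C_*r(y)^{n/2},\qquad\|e\|_{L^2(D)}\le C_*r(y)^{n/2+1}.
\]
The functions $w$ and $e$ are smooth and do not depend on $t$ or $\eta$. Interpolating with a sufficiently high Sobolev norm, we get at $y$
\[
|w|_3\le C_*r^{n/2-1/8},\qquad|e|_3\le C_*r^{n/2+7/8}.
\]
For small $r$, Lemma \ref{lem_coef} now gives
\[
|a|_1\le C_*r^{\alpha+1/8},\qquad|b|\le C_*r^{\alpha-7/8}.
\]
So \eqref{better} holds at $y$ if $r(y)\le r_*$, where $r_*>0$ is independent of $\eta$ and $t$. If $r(y)>r_*$, then \eqref{flat} gives $|a|_1+|b|\le C\eta\le r_*^\alpha/2$ once $\eta$ is small. This proves the claim.

By \eqref{lam}, increasing $t$ by $\tau$ increases $\hat g$-distances, and decreases $r$, by a factor of at most $e^{5\tau}$. Hence \eqref{better} implies $(H_{t+\tau})$ for $0\le\tau\le\tau_0$, with $\tau_0>0$ fixed. By induction, $(H_t)$ holds for all $t$. As $t\to\infty$ we have $r\to0$ on $\{\psi\ge0\}$, which is a neighborhood of $0$. Therefore $Q=0$ near $0$.

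Let us undo the normalization. After pulling back $g_2$ by a diffeomorphism which is the identity on $\R^n_-$, we have $g_2=\sigma^2g_1$ for a positive function $\sigma$. Moreover, there is an invertible matrix function $\mathcal A$, equal to $I$ on $\R^n_-$, which takes $g_1$-harmonic forms to $g_2$-harmonic forms. It remains to show that $\sigma=1$.

Let $0<k<n$, and let $u$ be $g_1$-harmonic. The forms $\mathcal A\,d\delta_{g_1}u$ and $d\delta_{g_2}(\mathcal Au)$ are $g_2$-harmonic and agree on $\R^n_-$, so they agree near $0$. Evaluate them at $y$, for solutions with vanishing $1$-jet at $y$ and with Hessian $H\otimes\omega$, where $H$ is trace free. This gives
\[
\mathcal A\,H_\wedge\,\mathcal A^{-1}=\sigma^{-2}H_\wedge,
\]
where $H_\wedge$ is the derivation induced by $H$ on $k$-forms. For $H=\mathrm{diag}(1,\dots,1,1-n)$ in an orthonormal frame, $H_\wedge$ has a non-zero eigenvalue. Comparing spectral radii gives $\sigma=1$.

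If $k=0$, then $\mathcal A\cdot1=1$ by unique continuation. Thus every $g_1$-harmonic function $u$ is $g_2$-harmonic, that is, $(n-2)g_1(d\sigma,du)=0$. Hence $\sigma$ is constant, and so $\sigma=1$. The case $k=n$ reduces to $k=0$ by the Hodge star. This proves Theorem \ref{thm_loc}. \qed

\section{The global problem. Proof of Theorems \ref{thm_BM} and \ref{thm_inv}}\label{sec_glob}

\subsection{Matching points by Green's operators}
As in \cite{LTU,KLU,OA1}, we label a point by the values at that point of the solutions generated in a fixed open set.

\begin{lem}\label{lem_sep}
Let $\cG$ be a Green's operator on $X$, and let $U\subset X$ be open and non-empty. For any finite set of points, the values of $\cG F$ at these points, with $F\in C_0^\infty(U)$, satisfy no non-trivial linear relation.
\end{lem}

\begin{proof}
Let $\mu$ be a current of order zero, supported at these points, with $\mu(\cG F)=0$ for all such $F$. The current $w:F\mapsto\mu(\cG F)$ satisfies $\Delta w=\mu$ and vanishes on $U$. By unique continuation it has finite support. On such currents $\Delta$ raises the order by two, so $w=0$ and $\mu=0$.
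\end{proof}

\begin{prop}\label{prop_cont}
Let $X_1,X_2$ be manifolds without boundary, with Green's operators $\cG_1,\cG_2$. Suppose that they have a common connected open set $U$ on which the metrics and the Green's operators agree. Fix a non-empty open $U'\Subset U$. Then the identity of $U$ extends to an isometric embedding $J:N\to X_2$ of a connected open set $N\subset X_1$, whose graph is closed in $X_1\times X_2$, and which satisfies
\begin{equation}\label{match}
J^*\cG_2F=\cG_1F,\qquad F\in C_0^\infty(U').
\end{equation}
\end{prop}

\begin{proof}
Call a point of $X_1$ \emph{matched} if some local isometry $J$ satisfies \eqref{match} near it. By Lemma \ref{lem_sep}, these local isometries agree on overlaps and define an injective map. Let $N$ be the component of the matched set which contains $U$. On $N\times N$, the kernel of $\cG_1-J^*\cG_2J_*$ is a product solution which vanishes for sources in $U'$. Hence it vanishes identically.

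Let $p_i\in N$, with $p_i\to p$ and $J(p_i)\to q$. For large $i$, the map
\[
\tilde J=\exp_{J(p_i)}\circ\, dJ\circ\exp_{p_i}^{-1}
\]
is a diffeomorphism on a normal ball $B(p_i,\varepsilon)$ containing $p$. Let $s\le\varepsilon$ be maximal with $B(p_i,s)\subset N$. On this ball $J=\tilde J$.

If $s<\varepsilon$, there is a point $z\in\p B(p_i,s)\setminus N$. Then $z\notin U$, and $\tilde J(z)\notin U$ because $J$ is injective. We identify neighborhoods of $z$ and $\tilde J(z)$ by $\tilde J$, and flatten the sphere. By Theorem \ref{thm_loc}, $J$ extends as an isometry to a neighborhood of $z$. Both sides of \eqref{match} are harmonic near $z$, so \eqref{match} persists there. Thus $z\in N$, a contradiction. Hence $s=\varepsilon$, so that $p\in N$ and $J(p)=q$.
\end{proof}

\subsection{Construction of a Green's operator from the data}
The main step of this section is the following result.

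\begin{prop}\label{prop_main}
Assume condition \emph{(ii)} of Theorem \ref{thm_BM}, with $M_2$ not necessarily complete. Then there are a polar set $Z\subset\Omega$ and an isometric embedding $J:\Omega\setminus Z\to M_2$ with $J|_\Gamma=\mathrm{id}$. If $M_2$ is complete, then $Z=\emptyset$.
\end{prop}

\begin{proof}
\emph{Step 1: attaching a collar.} Near a point of $\Gamma$, $\Lambda_j$ agrees modulo a smoothing operator with the map of a compact subdomain of $M_j$. This follows from \eqref{coer} and elliptic regularity. For data supported in a compact subset of the relative interior of $K$, the map $f\mapsto u_f|_{K'\setminus K}$ is smoothing. So \eqref{BM} shows that $\Lambda_1-\Lambda_2$ is smoothing on $\Gamma$. By \cite[Corollary 2.1]{JL}, for $n\ge3$ the full symbol of $\Lambda_j$ determines the Taylor series of the metric in boundary normal coordinates. Hence these series agree on $\Gamma$.

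Let $\Omega'\Subset\Omega$ be connected, relatively open, and meet $\Gamma$. Let $\varphi\ge0$ be a small non-zero smooth function with compact support in $\Gamma\cap\Omega'$. In boundary normal coordinates, attach $E=\{-\varphi(x')<x_n<0\}$ to both manifolds, with the same smooth extension of the metric. We obtain smooth manifolds $\tilde M_j$.

They again satisfy (A). For $0<k<n$, a cutoff gives
\[
\|\omega\|^2_{L^2}\le C\big(\cE(\omega)+\|\omega\|^2_{L^2(K_0)}\big),\qquad\omega\in C_0^\infty(\tilde M_j^{int}),
\]
with $K_0$ compact. The last term is removed by Rellich's theorem, because a closed and coclosed form with zero Dirichlet data vanishes by unique continuation. The Riesz theorem in $\cH_0(\tilde M_j)$ therefore defines Green's operators $\cG_j$ on $\tilde M_j^{int}$.

\emph{Step 2: comparing $\cG_1$ and $\cG_2$.} The orthogonal complement of $\cH_0(M_j)$ in $\cH_0(\tilde M_j)$ is the completion of the space of restrictions to $\overline E$ of test forms, for the quadratic form
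\[
\cE_j(v)=\cE_E(v)+\langle\Lambda_jf,f\rangle.
\]
Here $\cE_E$ is the energy on $E$, and $f$ denotes the Dirichlet data of $v$ on $\Gamma$. Cutting off to the collar and using \eqref{coer}, we see that $\cE_1$ and $\cE_2$ are equivalent. So there is a single Hilbert space $\mathcal N$, on which $\cE_2(v,v')=\cE_1((I+B)v,v')$, with $B$ self-adjoint and $I+B$ invertible.

Take $K=\overline{\Omega'}$ in (ii). Put $S=K'\setminus K$ and $\|v\|_S=\|u_f\|_{H^1(S)}$. By \eqref{BM} and \eqref{coer},
\[
|\cE_1(Bv,v')|\le C\|v\|_S\|v'\|_S,\qquad\cE_1(Bv)^{1/2}\le C\|v\|_S.
\]
For $F,F'\in C_0^\infty(E)$, let $v=\cG_1F$ and $v'=\cG_1F'$, viewed as elements of $\mathcal N$. Then $\cG_2F=(I+B)^{-1}v$, and so
\[
\big((\cG_1-\cG_2)F,F'\big)_{L^2}=\cE_1(Bv,v')-\cE_1\big((I+B)^{-1}Bv,Bv'\big).
\]
The right hand side is $O(\|v\|_S\|v'\|_S)$. It therefore equals $\mathcal B(\cG_1F|_S,\cG_1F'|_S)$ for a bounded bilinear form $\mathcal B$ on $H^1(S)$.

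Let $X_1=(\Omega'\cup E)\cap\tilde M_1^{int}$ and $X_2=\tilde M_2^{int}$. Define $\mathcal R$ by
\[
(\mathcal RF,F')_{L^2}=\mathcal B(\cG_1F|_S,\cG_1F'|_S),\qquad F,F'\in C_0^\infty(X_1).
\]
If $F=\Delta\phi$ with $\phi\in C_0^\infty(X_1)$, then $\cG_1F=\phi$ vanishes on $S$. Hence $\mathcal R\Delta=\Delta\mathcal R=0$. Thus $\cG_1'=\cG_1-\mathcal R$ is a Green's operator on $X_1$, and its kernel agrees with that of $\cG_2$ on $E\times E$. We apply Proposition \ref{prop_cont} to $\cG_1'$ and $\cG_2$, with $U$ a ball in $E$, and obtain $J:N\to X_2$.

\emph{Step 3: the set $X_1\setminus N$ is polar.} Let $p\in\p N$. By Lemma \ref{lem_sep} there is $F\in C_0^\infty(U')$ such that $v=\cG_1'F$ does not vanish at $p$. Choose $\phi_i\in C_0^\infty(X_2)$ converging to $\cG_2F$ in energy. Since the graph of $J$ is closed, the forms $J^*\phi_i$, extended by zero, are smooth on $X_1$ and have supports in $N$.

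These forms are Cauchy in $H^1_{loc}(X_1)$. For $0<k<n$ this follows from (A) and ellipticity. For $k=0,n$ it follows from the Poincar\'e inequality and convergence on $U$. By \eqref{match}, the limit is $1_Nv$.

Pairing with $v/|v|^2$, we see that for every scalar cutoff $\chi$ supported near $p$, the function $\chi1_N$ is an $H^1$-limit of smooth functions with compact support in $N$. In particular, $1_N\in H^1$ near $p$, so $1_N=1$ almost everywhere there. Thus $\chi$ itself is such a limit, and $X_1\setminus N$ has capacity zero near $p$. It follows also that $\overline N$ is open, so $N$ is dense.

Suppose now that $M_2$ is complete and $N\ne X_1$. Then there is a geodesic segment in $X_1$ which lies in $N$ except for its endpoint $p\notin N$. Its image under $J$ converges in $\tilde M_2$. Since the graph is closed, the limit lies on $\p\tilde M_2$, where $\cG_2F$ vanishes. So $\cG_1'F(p)=0$ for all $F\in C_0^\infty(U')$, contrary to Lemma \ref{lem_sep}. Thus $N=X_1$ in this case.

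\emph{Step 4: conclusion.} On $E\cap N$ we have $J^*\cG_2F=\cG_1'F=\cG_2F$, so $J=\mathrm{id}$ there by Lemma \ref{lem_sep}. By density and closedness, $\overline E\cap X_1\subset N$, and $J=\mathrm{id}$ on this set. Since $J$ is injective, it maps $N\cap M_1$ into $M_2$.

Now let $\Omega'$ increase to $\Omega$, and let $\{\varphi>0\}$ increase to $\Gamma$. Two of the resulting embeddings agree to first order at a point of $\Gamma$, and the intersection of their domains is connected. So they agree on it. Together they define a local isometry on $\Omega\setminus Z$, where $Z$ is closed and is contained in a countable union of sets of capacity zero. This map is open. If it took the same value at two points, then one of the embeddings would fail to be injective, because polar sets are nowhere dense. If $M_2$ is complete, then $Z=\emptyset$ by Step 3.
\end{proof}

\subsection{Proof of Theorem \ref{thm_BM}}
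Proposition \ref{prop_main} shows that (ii) implies (i). Assume (i), and identify $\Omega$ with $J(\Omega)$. Given $K$, choose $\chi\in C_0^\infty(\Omega)$ equal to $1$ near $K$, and put $K'=\supp\chi$. If $f$ is supported in $K\cap\Gamma$, then $\chi u_f$ has Dirichlet data $f$ in both manifolds. Hence
\[
\langle\Lambda_jf,f\rangle=\cE(\chi u_f)-\cE(w_j),
\]
where $w_j$ is the $\cE$-projection of $\chi u_f$ onto $\cH_0(M_j)$. For test forms $\phi$ we have $\cE(w_j,\phi)=([\Delta,\chi]u_f,\phi)_{L^2}$. So \eqref{coer} gives $\cE(w_j)\le C\|u_f\|^2_{H^1(K'\setminus K)}$, and \eqref{BM} follows. \qed

\subsection{Proof of Theorem \ref{thm_inv}}
Removing a polar set does not change the infimum of the energy for given Dirichlet data. This proves sufficiency.

Conversely, let $\Lambda_1=\Lambda_2$. Then (ii) holds with $\Omega=M_1^\Gamma$, and also with the manifolds exchanged. Proposition \ref{prop_main} gives isometric embeddings
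\[
J:M_1^\Gamma\setminus Z\to M_2^\Gamma,\qquad J':M_2^\Gamma\setminus Z'\to M_1^\Gamma.
\]
The sets $Z_1=Z\cup J^{-1}(Z')$ and $Z_2=Z'\cup J'^{-1}(Z)$ are polar, so their complements are connected. On these complements, $J'J$ and $JJ'$ are local isometries which are the identity on $\Gamma$, and hence everywhere. Thus $J$ maps $M_1^\Gamma\setminus Z_1$ isometrically onto $M_2^\Gamma\setminus Z_2$.

If $M_2$ is complete, then $J$ is defined on all of $M_1^\Gamma$, and the complement of its image is a closed subset of $Z_2$. If both manifolds are complete, then $J:M_1^\Gamma\to M_2^\Gamma$ is bijective. It extends to the metric completions $M_1$ and $M_2$, and the extension is smooth in boundary normal coordinates. \qed

\end{document}
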